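\documentclass[12pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\A{\mathcal A}
\def\B{\mathcal B}
\def\D{\mathcal D}
\def\LL{\mathcal L}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\PP{\mathcal P}
\def\Q{\mathcal Q}
\def\R{\mathcal R}
\def\U{\mathcal U}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\op{\mathrm{op}}
\def\vt{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\alg}{alg}

\begin{document}

\title[The first $L^2$-Betti number and property $\Gamma$]{Vanishing of the first $L^2$-Betti number for type ${\rm II}_1$ factors with property $\Gamma$}
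\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Connes and Shlyakhtenko introduced $L^2$-Betti numbers of finite von Neumann algebras in \cite{CS} and showed that the first one vanishes when the center is diffuse. We prove that it vanishes for every type ${\rm II}_1$ factor $\M$ with property $\Gamma$, separable or not. Equivalently, every derivation from $\M$ into the operators affiliated with $\M\vt\M^{\op}$ is inner, with \emph{no continuity assumption}.

The proof rests on an algebraic single generation theorem: any finitely many elements of $\M$ are \emph{exactly} $*$-polynomials in one operator of $\M$. We also prove that every type ${\rm II}_1$ factor with separable predual embeds in a \emph{non-$\Gamma$} factor with separable predual whose first $L^2$-Betti number is zero.
\end{abstract}

\maketitle

\section{Introduction}

Let $\M$ be a type ${\rm II}_1$ factor with trace $\tau$, and write $\U(\M)$ for the algebra of operators affiliated with $\M\vt\M^{\op}$. It is an $\M$-bimodule under $a\cdot\xi\cdot b=(a\otimes b^{\op})\xi$. A \emph{derivation} is a linear map $\delta:\M\to\U(\M)$ with $\delta(ab)=a\cdot\delta(b)+\delta(a)\cdot b$. It is \emph{inner} if $\delta(a)=a\cdot\xi-\xi\cdot a$ for some $\xi\in\U(\M)$.

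In \cite{CS}, Connes and Shlyakhtenko defined the $L^2$-Betti numbers $\beta_k^{(2)}(\M)$ through algebraic Hochschild homology. Thom \cite[Section 3]{Thom} identified $\beta_1^{(2)}(\M)$ with the dimension of the module of derivations modulo inner ones, and showed that it is zero exactly when all derivations are inner. The definition involves no topology on $\M$. So a derivation need not be determined by its values on a weakly dense subalgebra, and this is what makes the invariant hard to compute.

For a finite von Neumann algebra with diffuse center, $\beta_1^{(2)}$ vanishes by \cite[Corollary 3.5]{CS}, and Thom extended this to all degrees. The vanishing results for factors concern \emph{continuous} derivations. Thom treated non-prime factors and factors with a Cartan subalgebra. Alekseev and Kyed \cite{AK} treated factors with property (T) or property $\Gamma$. Popa and Vaes \cite{PV} then proved that every derivation which is continuous from the norm topology to the measure topology is inner, and they left the original invariant open. Continuity is a real restriction. Huang, Kudaybergenov, Sukochev and Yan \cite{HKSY} recently showed that the free group factors have outer derivations, and that one outer derivation forces $\beta_1^{(2)}=\infty$. This leaves the vanishing side of the question.

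\begin{problem}
Which type ${\rm II}_1$ factors $\M$ satisfy $\beta_1^{(2)}(\M)=0$? In particular, does the theorem of Connes and Shlyakhtenko remain true if a diffuse center is replaced by property $\Gamma$?
\end{problem}

Here $\M$ has \emph{property $\Gamma$} if every finite subset of $\M$ almost commutes, in the norm $\|x\|_2=\tau(x^*x)^{1/2}$ and to any prescribed accuracy, with a unitary of trace zero. Otherwise $\M$ is \emph{non-$\Gamma$}. Our main theorem answers the second question.

\vspace{0.2cm}
\textsc{Theorem} \ref{main}. \emph{If $\M$ is a type ${\rm II}_1$ factor with property $\Gamma$, then every derivation $\M\to\U(\M)$ is inner. Hence $\beta_1^{(2)}(\M)=0$.}
\vspace{0.2cm}

The proof needs only almost central \emph{projections}, and no almost central matrix algebras. Thus it covers the factors with property $\Gamma$ whose central sequence algebra is abelian, such as the factor of Dixmier and Lance \cite{DL}.

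Our starting point is an idea of Shen and Shi \cite[Lemmas 3.4 and 3.8]{ShenShi}, which they used to detect property $\Gamma$ on a single operator and which builds on the cut-and-paste method of \cite{Shen}. Cutting an operator by an almost central partition of unity leaves a very sparse matrix, and many sparse matrices can be stored in one operator. Repeating this along commuting matrix subfactors, they find one operator $z$ such that $W^*(z)$ nearly contains a given finite set. For discontinuous derivations, neither the approximation nor the weak closure is allowed. So we store infinitely many sparse pieces at once, in such a way that a fixed polynomial reads all of them back. There are three steps.

\vspace{0.2cm}
\noindent\textbf{Step One.} We consider $q$ linear equations in one matrix unknown $w$, whose left sides are fixed expressions in left and right multiplications. For large $q$ the system is highly overdetermined. Nevertheless, Proposition \ref{extension} shows that an arbitrarily small perturbation of the coefficients, made in a new tensor factor, renders it solvable for all \emph{block diagonal} right sides, up to an error of small rank.

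\vspace{0.2cm}
\noindent\textbf{Step Two.} Property $\Gamma$ lets us write any $q$-tuple as a rapidly convergent series of block diagonal tuples, and we solve for these one after another. The new coefficients do not commute with the earlier solutions, so each perturbation spoils the preceding equations. We deal with this by running three systems in rotation, each of which cancels in advance the error that the next one will make. The outcome is the following theorem.

\vspace{0.2cm}
\textsc{Theorem} \ref{single}. \emph{Let $\M$ be a type ${\rm II}_1$ factor with property $\Gamma$. For all $x_1,\ldots,x_q\in\M$ there exist $z\in\M$ and noncommutative polynomials $p_1,\ldots,p_q$ such that $x_l=p_l(z,z^*)$ for $1\le l\le q$.}
\vspace{0.2cm}

For comparison, Ge and Popa \cite{GP} proved that a factor with property $\Gamma$ and separable predual is singly generated as a von Neumann algebra, and the same has been announced for all type ${\rm II}_1$ factors with separable predual \cite{OAI}. The algebraic statement above does not hold for all type ${\rm II}_1$ factors (Remark \ref{failure}).

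\vspace{0.2cm}
\noindent\textbf{Step Three.} We apply Theorem \ref{single} in the relative commutant of a type ${\rm I}_n$ subfactor. This bounds the rank of each value of a suitably normalized derivation by $2/n^2$, and Theorem \ref{main} follows.

\vspace{0.2cm}
Theorem \ref{main} can also be applied to subfactors. In this way we show that vanishing occurs beyond property $\Gamma$.

\vspace{0.2cm}
\textsc{Theorem} \ref{full}. \emph{Every type ${\rm II}_1$ factor with separable predual embeds in a non-$\Gamma$ type ${\rm II}_1$ factor $\M$ with separable predual such that $\beta_1^{(2)}(\M)=0$.}
\vspace{0.2cm}

We do not obtain a complete description of the factors with $\beta_1^{(2)}=0$. For instance, our method does not decide the case of property (T) factors, and we make no claim about higher $L^2$-Betti numbers.

Section 2 fixes notation and records the cutting and pasting lemmas. Sections 3, 4 and 5 carry out the three steps. Section 6 contains the non-$\Gamma$ examples.

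\section{Preliminaries and Notation}

For a subset $\mathcal S$ of $\M$, let $\alg^*(\mathcal S)$ be the unital $*$-algebra generated by $\mathcal S$, with no closure taken. A \emph{matrix subfactor} is a subfactor of type ${\rm I}_n$ containing the identity $I$ of $\M$. If $\N$ is one, we identify $\M$ with $\N\otimes(\N'\cap\M)$. Operations on tuples are performed entrywise, and $\|(x_1,\ldots,x_q)\|_2^2=\sum_l\|x_l\|_2^2$.

Let $\xi$ be affiliated with a finite von Neumann algebra with a fixed faithful normal tracial state. Its \emph{rank} $\rk(\xi)$ is the trace of its support projection, which equals the trace of its range projection. We have
\begin{equation*}
\rk(\xi+\eta)\le\rk(\xi)+\rk(\eta),\qquad \rk(\xi\eta)\le\min\{\rk(\xi),\rk(\eta)\}.
\end{equation*}
Vectors in $L^2(\M)$ are regarded as operators affiliated with $\M$.

Property $\Gamma$ enters our argument only through the next lemma. It is a standard consequence of Dixmier's work \cite{Dix}, and it is the cutting step in \cite[Lemma 3.4]{ShenShi}.

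\begin{lemma}\label{cut}
Suppose that $\M$ has property $\Gamma$. Let $\A$ be a matrix subfactor of $\M$, and let $x\in\M^q$, $m\in\mathbb N$ and $\varepsilon>0$. Then $\A'\cap\M$ contains a type ${\rm I}_m$ subfactor with matrix units $\{e_{ij}\}$ such that
\begin{equation*}
\Big\|x-\sum_{i=1}^m e_{ii}xe_{ii}\Big\|_2<\varepsilon .
\end{equation*}
\end{lemma}

\begin{proof}
The factor $\PP=\A'\cap\M$ is isomorphic to a corner of $\M$, so it has property $\Gamma$ (see \cite[Lemma 2.5]{ShenShi}). View the components of $x$ as matrices over $\PP$. By \cite[Proposition 7.1]{CPSS}, their entries lie in a subfactor $\PP_0$ of $\PP$ with separable predual and property $\Gamma$. The central sequence algebra of $\PP_0$ is diffuse \cite{Dix}, so it contains a partition of unity into $m$ projections of equal trace. Lift it to a sequence of such partitions in $\PP_0$. A suitable member of the sequence satisfies the inequality, and it extends to a system of matrix units in $\PP_0$.
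\end{proof}

We also need two simple pasting operations.

\begin{lemma}\label{paste}
Let $\M$ be a type ${\rm II}_1$ factor and $b_1,\ldots,b_n\in\M$. Assume that one of the following holds:
\begin{enumerate}[label={\rm(\roman*)}]
\item all the $b_l$ commute with a type ${\rm I}_n$ subfactor of $\M$;
\item $\rk(b_l)\le 1/(2n^2)$ for all $l$.
\end{enumerate}
Then $b_1,\ldots,b_n\in\alg^*(v,b)$ for some $v,b\in\M$.
\end{lemma}

\begin{proof}
(i). Let $\{e_{ij}\}$ be matrix units of the subfactor. Put $v=\sum_{i<n}e_{i,i+1}$ and $b=\sum_l e_{ll}b_l$. Then $\alg^*(v)$ contains every $e_{ij}$, and $b_l=\sum_i e_{il}be_{li}$.

(ii). The join of the support and range projections of all the $b_l$ has trace at most $1/n$. So there is a type ${\rm I}_n$ subfactor with matrix units $\{e_{ij}\}$ such that $b_l=e_{11}b_le_{11}$ for all $l$. Apply the construction in (i) to the elements $\tilde b_l=\sum_i e_{i1}b_le_{1i}$, and note that $b_l=e_{11}\tilde b_l$.
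\end{proof}

\section{An overdetermined linear system over matrix algebras}

Throughout this section, $q$ is a fixed positive integer. The goal is Proposition \ref{extension}, in which one unknown produces $q$ prescribed outputs. This is reminiscent of the Ornstein--Weiss map over a free group \cite{OW}, although that map is not used.

\begin{definition}\label{system}
A \textbf{system} over a unital algebra $\B$ is a tuple
\begin{equation*}
s=(a,b,c_1,\ldots,c_{2q},d_1,\ldots,d_{2q})\in\B^{4q+2}.
\end{equation*}
For $w$ in a $\B$-bimodule, put
\begin{equation*}
H(w)=aw-wb,\qquad \Delta_l(w)=c_lw-wd_l\quad(1\le l\le 2q),
\end{equation*}
and define the $q$-tuple
\begin{equation}\label{Ts}
T_s(w)=\big(H(\Delta_l(w))+\Delta_{q+l}(w)\big)_{l=1}^q .
\end{equation}
The system is \textbf{nilpotent} if, for some $k$, all products $c_{l_1}\cdots c_{l_k}$ and all products $d_{l_1}\cdots d_{l_k}$ are zero.
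\end{definition}

Each component of $T_s(w)$ is a sum of six terms, each obtained from $w$ by left and right multiplication. If $s$ and $s'$ are nilpotent systems over $\B$ and $\N$, then $s\otimes I+I\otimes s'$ is a nilpotent system over $\B\otimes\N$.

The first lemma will be used to solve the equations involving the $\Delta_l$. It is a finite-dimensional model of the differential equations satisfied by Chen's iterated integrals \cite{Chen}. For one letter and $L=1$, it is the familiar fact that the Heisenberg relation holds for matrices up to small rank.

\begin{lemma}\label{primitives}
Let $L\in\mathbb N$ and $\theta>0$. There exist $p\in\mathbb N$, strictly upper triangular matrices $\partial_1,\ldots,\partial_{2q}\in M_p(\CC)$, a diagonal projection $g\in M_p(\CC)$ with $\tau(g)>1-\theta$, and matrices $t_\alpha\in M_p(\CC)$, indexed by the words $\alpha$ of length $|\alpha|\le L$ in the letters $1,\ldots,2q$, such that $t_\emptyset=I$ and
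\begin{equation}\label{tower}
[\partial_l,t_{k\alpha}]\,g=
\begin{cases} t_\alpha g,& k=l,\\ 0,& k\ne l,\end{cases}
\qquad\text{whenever } |\alpha|<L .
\end{equation}
\end{lemma}

\begin{proof}
Consider the polynomial ring in commuting variables $X_\alpha$, $1\le|\alpha|\le L$. Give $X_\alpha$ the weight $|\alpha|$, and put $X_\emptyset=1$. Let $\partial_l$ be the derivation of this ring with $\partial_lX_{l\alpha}=X_\alpha$ and $\partial_lX_{k\alpha}=0$ for $k\ne l$. It lowers weights by one.

Let $V_\nu$ be the span of the monomials of weight at most $\nu$. Take these monomials, listed by increasing weight, as an orthonormal basis. Each $\partial_l$ restricts to a strictly upper triangular matrix on $V_\nu$. Let $t_\alpha$ be multiplication by $X_\alpha$ followed by deletion of the monomials of weight greater than $\nu$, and let $g$ be the projection onto $V_{\nu-L}$. For $f\in V_{\nu-L}$ nothing is deleted, and the Leibniz rule gives $[\partial_l,t_{k\alpha}]f=(\partial_lX_{k\alpha})f$. This is \eqref{tower}.

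Finally, $\dim V_\nu$ is asymptotic to a positive constant times a power of $\nu$. Hence $\tau(g)=\dim V_{\nu-L}/\dim V_\nu>1-\theta$ for large $\nu$.
\end{proof}

Lemma \ref{primitives} applies to right sides that commute with all of $M_p(\CC)$, whereas property $\Gamma$ only provides elements that commute with a diagonal subalgebra. The next lemma bridges this gap. It is an exact form of cut-and-paste: the entries of a block diagonal matrix are moved to unused off-diagonal positions, and one commutator recovers them.

Let $\Omega=\{0,1\}^p$, and let $M_\Omega(\CC)$ be the algebra of matrices indexed by $\Omega$. For $\sigma\in\Omega$ and $1\le i\le p$, let $\sigma^i$ be $\sigma$ with its $i$-th coordinate switched. In $M_\Omega(\CC)\otimes M_p(\CC)$, define
\begin{equation*}
\lambda=\sum_{\sigma,i}\sigma(i)\,e_{\sigma,\sigma}\otimes e_{ii},
\qquad
u=\sum_{\sigma,i}e_{\sigma^i,\sigma}\otimes e_{ii}.
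\end{equation*}
Then $\lambda$ is a diagonal projection and $u$ is a self-adjoint unitary.

\begin{lemma}\label{lamp}
Let $\B$ be a matrix algebra and $\D$ the diagonal subalgebra of $M_\Omega(\CC)\otimes M_p(\CC)$. There is a linear map $Y:\B\otimes\D\to\B\otimes M_\Omega(\CC)$ such that
\begin{equation*}
[\lambda,Y(r)\otimes I]=ur\qquad\text{for all } r\in\B\otimes\D .
\end{equation*}
\end{lemma}

\begin{proof}
Since $\sigma^i$ and $\sigma$ differ only in the $i$-th coordinate,
\begin{equation*}
[\lambda,e_{\sigma^i,\sigma}\otimes I]=(1-2\sigma(i))\,e_{\sigma^i,\sigma}\otimes e_{ii}
=(1-2\sigma(i))\,u\,(e_{\sigma,\sigma}\otimes e_{ii}).
\end{equation*}
For $r=\sum_{\sigma,i}r_{\sigma,i}\otimes e_{\sigma,\sigma}\otimes e_{ii}$, take $Y(r)=\sum_{\sigma,i}(1-2\sigma(i))\,r_{\sigma,i}\otimes e_{\sigma^i,\sigma}$.
\end{proof}

\begin{proposition}\label{extension}
Let $s$ be a nilpotent system over a full matrix algebra $\B$, and let $\theta>0$. There exist a full matrix algebra $\N$ with diagonal subalgebra $\D$, a projection $g\in\N$ with $\tau(g)>1-\theta$, and a nilpotent system $s'$ over $\N$ with the following property. For every $\gamma>0$, there is a linear map $S:(\B\otimes\D)^q\to\B\otimes\N$ such that the system $\tilde s=s\otimes I+\gamma I\otimes s'$ satisfies
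\begin{equation*}
T_{\tilde s}(S(r))\,g=r\,g\qquad\text{for all } r\in(\B\otimes\D)^q .
\end{equation*}
\end{proposition}

\begin{proof}
Write $H^0$ and $\Delta_l^0$ for the operators attached to $s$. Let $k$ be as in the definition of nilpotency, and put $L=2k$. Every product of $L$ of the operators $\Delta_l^0$ is zero, since each term of its expansion has at least $k$ factors on one side.

Apply Lemma \ref{primitives} to $L$ and $\theta$, and put $\N=M_\Omega(\CC)\otimes M_p(\CC)$. We regard $\partial_l$ and $g$ as elements of $\N$. Consider first the auxiliary system
\begin{equation*}
\hat s=s\otimes I+\gamma I\otimes(\lambda,\lambda,\partial_1,\ldots,\partial_{2q},\partial_1,\ldots,\partial_{2q}).
\end{equation*}
Its operators are $H=H^0+\gamma[\lambda,\,\cdot\,]$ and $\Delta_l=\Delta_l^0+\gamma[\partial_l,\,\cdot\,]$.

Given $r=(r_1,\ldots,r_q)$, define elements of $\B\otimes M_\Omega(\CC)$ by
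\begin{equation*}
y_l=\gamma^{-1}Y(r_l),\qquad y_{q+l}=-H^0(y_l)\qquad(1\le l\le q).
\end{equation*}
By Lemma \ref{lamp},
\begin{equation}\label{first}
H(y_l\otimes I)+y_{q+l}\otimes I=ur_l\qquad(1\le l\le q).
\end{equation}
Define $y_\alpha$ for longer words by the rule $y_{l\alpha}=\Delta_l^0(y_\alpha)$, where $\alpha\neq\emptyset$. Then $y_\alpha=0$ when $|\alpha|=L+1$. Put
\begin{equation*}
w=\sum_{1\le|\alpha|\le L}(-1)^{|\alpha|-1}\gamma^{-|\alpha|}\,y_\alpha\otimes t_\alpha .
\end{equation*}
For $1\le l\le 2q$ we have
\begin{equation*}
\Delta_l^0(w)=\sum_{1\le|\alpha|<L}(-1)^{|\alpha|-1}\gamma^{-|\alpha|}\,y_{l\alpha}\otimes t_\alpha ,
\end{equation*}
while \eqref{tower} gives
\begin{equation*}
\gamma[\partial_l,w]\,g=\Big(y_l\otimes I+\sum_{1\le|\alpha|<L}(-1)^{|\alpha|}\gamma^{-|\alpha|}\,y_{l\alpha}\otimes t_\alpha\Big)g .
\end{equation*}
Therefore $\Delta_l(w)g=(y_l\otimes I)g$. The projection $g$ commutes with $\B$ and with $\lambda$, so $H(v)g=H(vg)$ for every $v$. Together with \eqref{first}, this yields
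\begin{equation*}
T_{\hat s}(w)\,g=ur\,g .
\end{equation*}

It remains to remove the factor $u$. Let
\begin{equation*}
s'=(u\lambda u,\ \lambda,\ u\partial_1u,\ldots,u\partial_{2q}u,\ \partial_1,\ldots,\partial_{2q}).
\end{equation*}
This system is nilpotent and does not depend on $\gamma$. As $u$ commutes with $\B$, the system $\tilde s$ arises from $\hat s$ by conjugating all left coefficients by $u$. Hence $T_{\tilde s}(uw)=uT_{\hat s}(w)$. Since $u^2=I$ and $w$ depends linearly on $r$, the map $S(r)=uw$ is as required.
\end{proof}

\section{Polynomials in a single operator in factors with property \texorpdfstring{$\Gamma$}{Gamma}}

This section is devoted to the following theorem.

\begin{theorem}\label{single}
Let $\M$ be a type ${\rm II}_1$ factor with property $\Gamma$. Every finite subset of $\M$ is contained in $\alg^*(z)$ for some $z\in\M$.
\end{theorem}

We prove it after two preparations. The first one stores an arbitrary tuple in three operators.

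\begin{proposition}\label{three}
Let $\M$ be a type ${\rm II}_1$ factor with property $\Gamma$ and $\N_0$ a matrix subfactor of $\M$. Let $x\in\M^q$ and $\theta>0$. There exist $w^{(0)},w^{(1)},w^{(2)}\in\M$ and systems $s^{(0)},s^{(1)},s^{(2)}$ over $\N_0'\cap\M$ such that each component of
\begin{equation*}
x-\sum_{k=0}^2T_{s^{(k)}}(w^{(k)})
\end{equation*}
has rank at most $19\theta$.
\end{proposition}

\begin{proof}
\textbf{Step One: the matrix data.} These are chosen without reference to $\M$ or $x$. For $j=-2,-1,0$, let $\B_j=\CC$ and let $s_j$ be the zero system. Put $C_0=1$, and write $T_j$ for $T_{s_j}$.

For $j=1,2,\ldots$ in turn, apply Proposition \ref{extension} to the system $s_{j-3}$ over $\B_{j-3}$ and to the number $2^{-j}\theta$. We obtain $\N_j$, $\D_j$, $g_j$ and $s_j'$. Put
\begin{equation*}
\B_j=\B_{j-3}\otimes\N_j,\qquad s_j=s_{j-3}\otimes I+\gamma_jI\otimes s_j' .
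\end{equation*}
Here $\gamma_j>0$ is chosen so small that the entries of $\gamma_js_j'$ have norm at most $2^{-j}$ and that, for every unital $*$-embedding of $\B_j$ in a type ${\rm II}_1$ factor,
\begin{equation}\label{small}
\|(T_j-T_{j-3})(w)\|_2\le 2^{-j}C_{j-1}^{-1}\|w\|_2\qquad\text{for all } w .
\end{equation}
This is possible by the form of \eqref{Ts}. The system $s_j$ is nilpotent. Let $S_j$ be the linear map given by Proposition \ref{extension} for $\gamma=\gamma_j$, and fix $C_j\ge1$ such that $\|S_j(r)\|_2\le C_j\|r\|_2$ for all $r$.

\vspace{0.2cm}
\noindent\textbf{Step Two: cutting $x$.} By Lemma \ref{cut}, we can successively realize $\N_1,\N_2,\ldots$ as matrix subfactors of $\M$, commuting with one another and with $\N_0$, so that
\begin{equation*}
\|x-F_j(x)\|_2\le 2^{-j-2}/\max\{C_1,\ldots,C_{j+1}\}.
\end{equation*}
Here $F_j$ is the trace-preserving conditional expectation onto $\D_j'\cap\M$. The $F_j$ are commuting projections on $L^2(\M)$. So $E_j=\prod_{i\ge j}F_i$ is the conditional expectation onto the relative commutant of $\bigcup_{i\ge j}\D_i$, and
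\begin{equation*}
\|x-E_j(x)\|_2\le\sum_{i\ge j}\|x-F_i(x)\|_2\le 2^{-j-1}C_{j+1}^{-1}.
\end{equation*}
Put $x^{[1]}=E_1(x)$ and $x^{[j]}=E_j(x)-E_{j-1}(x)$ for $j\ge2$. Then $x^{[j]}$ commutes with $\D_i$ for all $i\ge j$. Since $x^{[j]}=E_j(x-E_{j-1}(x))$, we also have
\begin{equation}\label{decay}
\|x^{[j]}\|_2\le 2^{-j}C_j^{-1}\qquad(j\ge2).
\end{equation}

Under the identification $\M=\B_j\otimes(\B_j'\cap\M)$, we have
\begin{equation*}
\D_j'\cap\M=(\B_{j-3}\otimes\D_j)\otimes(\B_j'\cap\M).
\end{equation*}
Tensoring with the identity map, we extend $S_j$ to a map $(\D_j'\cap\M)^q\to\M$. The extension is a bimodule map over $\B_j'\cap\M$, and it still satisfies
\begin{equation}\label{solve}
\|S_j(r)\|_2\le C_j\|r\|_2,\qquad T_j(S_j(r))\,g_j=r\,g_j .
\end{equation}

\vspace{0.2cm}
\noindent\textbf{Step Three: solving in rotation.} Put $W_j=0$ for $j\le0$. For $j\ge1$, define
\begin{equation}\label{recursion}
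\begin{aligned}
v_j&=(T_j-T_{j-3})(W_{j-3}), & r_j&=x^{[j]}-v_{j+1},\\
w_j&=S_j(r_j), & W_j&=W_{j-3}+w_j .
\end{aligned}
\end{equation}
Thus $v_j$ is the error caused by the $j$-th perturbation, and it is cancelled at stage $j-1$. The definition is not circular, because $v_{j+1}$ involves only $W_{j-2}$.

We check by induction that $r_j$ lies in the domain of $S_j$ and that
\begin{equation}\label{commute}
W_j \text{ commutes with } \D_i\text{ for all } i\ge j+2 .
\end{equation}
Let $i=j$ or $i\ge j+2$. By the inductive hypothesis, $W_{j-2}$ commutes with $\D_i$. The coefficients of $T_{j+1}$ and $T_{j-2}$ lie in $\B_{j+1}$, which is generated by $\N_{j+1},\N_{j-2},\N_{j-5},\ldots$. So they commute with $\D_i$ as well. Hence $v_{j+1}$ and $r_j$ commute with $\D_i$. The case $i=j$ shows that $w_j$ is defined. For $i\ge j+2$ we have $\D_i\subseteq\B_j'\cap\M$, and the bimodule property of $S_j$ shows that $w_j$ commutes with $\D_i$. This proves \eqref{commute}.

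Let $A_j=1+\sum_{i=1}^j\|w_i\|_2$. By \eqref{small}, \eqref{decay} and \eqref{solve}, for $j\ge2$,
\begin{equation*}
\|w_j\|_2\le 2^{-j}+2^{-j-1}\|W_{j-2}\|_2\le 2^{-j}A_{j-1}.
\end{equation*}
So $A_j\le(1+2^{-j})A_{j-1}$, and $\sum_j\|w_j\|_2<\infty$. In particular, $\|v_j\|_2\to0$ by \eqref{small}.

Let $g=\bigwedge_jg_j$. Then $\tau(g)\ge1-\theta$. From \eqref{solve} and \eqref{recursion},
\begin{equation*}
\big(T_j(W_j)-T_{j-3}(W_{j-3})\big)g=\big(T_j(w_j)+v_j\big)g=\big(x^{[j]}+v_j-v_{j+1}\big)g .
\end{equation*}
Summing over $1\le j\le J$ and using $v_1=0$, we get
\begin{equation}\label{telescope}
\sum_{j=J-2}^{J}T_j(W_j)\,g=\big(E_J(x)-v_{J+1}\big)g .
\end{equation}

\vspace{0.2cm}
\noindent\textbf{Step Four: the limit.} Fix $k\in\{0,1,2\}$ and let $j\to\infty$ with $j\equiv k\pmod 3$. Then $s_j$ converges in the operator norm to a system $s^{(k)}$ over $\N_0'\cap\M$, and $W_j$ converges in $L^2(\M)$ to a vector $W^{(k)}$. By \eqref{telescope},
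\begin{equation*}
\Big(x-\sum_{k=0}^2T_{s^{(k)}}(W^{(k)})\Big)g=0 .
\end{equation*}
So each component of the tuple in parentheses has rank at most $\theta$. Cutting by a spectral projection of $|W^{(k)}|$, we find $w^{(k)}\in\M$ with $\rk(W^{(k)}-w^{(k)})\le\theta$. Replacing each $W^{(k)}$ by $w^{(k)}$ changes each component by a sum of $18$ terms of rank at most $\theta$. The proposition follows.
\end{proof}

\begin{corollary}\label{seven}
Let $\M$ be a type ${\rm II}_1$ factor with property $\Gamma$. Every finite subset of $\M$ is contained in $\alg^*(y_1,\ldots,y_7)$ for some $y_1,\ldots,y_7\in\M$.
\end{corollary}

\begin{proof}
List the set as $x=(x_1,\ldots,x_q)$. Let $\N_0$ be a type ${\rm I}_n$ subfactor with $n=3(4q+2)$, and apply Proposition \ref{three} with $19\theta=1/(2q^2)$. By Lemma \ref{paste}(i), the $n$ entries of the three systems lie in a $*$-algebra with two generators. By Lemma \ref{paste}(ii), so do the $q$ components of $x-\sum_kT_{s^{(k)}}(w^{(k)})$. Take these four generators together with $w^{(0)},w^{(1)},w^{(2)}$.
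\end{proof}

To pass from seven generators to one, we use a classical matrix trick (compare \cite[Lemma 3.5]{ShenShi}), which involves only polynomials.

\begin{proof}[Proof of Theorem \ref{single}]
Let $\N$ be a type ${\rm I}_9$ subfactor with matrix units $\{e_{ij}\}$. The factor $\N'\cap\M$ has property $\Gamma$. Applying Corollary \ref{seven} to the matrix entries of the given elements, we find $y_1,\ldots,y_7\in\N'\cap\M$ such that the given set lies in $\alg^*(\N,y_1,\ldots,y_7)$. Define self-adjoint elements
\begin{equation*}
a=\sum_{j=1}^9je_{jj},\qquad
b=\sum_{j=1}^8(e_{j9}+e_{9j})+\sum_{j=1}^7\big(y_je_{j,j+1}+y_j^*e_{j+1,j}\big),
\end{equation*}
and let $z=a+ib$. Each $e_{jj}$ is a polynomial in $a$, and $e_{j9}=e_{jj}be_{99}$ for $j\le8$. Thus $\N\subseteq\alg^*(z)$. Moreover, $y_j=\sum_{k=1}^9e_{kj}\,b\,e_{j+1,k}$ lies in $\alg^*(z)$ for $j\le 7$.
\end{proof}

\section{Derivations on type \texorpdfstring{${\rm II}_1$}{II1} factors with property \texorpdfstring{$\Gamma$}{Gamma}}

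Call a self-adjoint element $h\in\M$ \emph{diffuse} if its spectral distribution $\mu$ with respect to $\tau$ has no atoms. The diagonal is then a null set for $\mu\times\mu$. So $h\otimes I-I\otimes h^{\op}$ has trivial kernel, and it is invertible in $\U(\M)$. It follows that every derivation can be made to vanish at $h$ by subtracting an inner derivation.

We state the next result for subfactors, as this will be needed in Section 6.

\begin{proposition}\label{vanish}
Let $\M$ be a type ${\rm II}_1$ factor, $\PP\subseteq\M$ a type ${\rm II}_1$ subfactor with property $\Gamma$, and $h\in\PP$ a diffuse element. If a derivation $\delta:\PP\to\U(\M)$ satisfies $\delta(h)=0$, then $\delta=0$.
\end{proposition}

\begin{proof}
Fix $x\in\PP$ and $n\in\mathbb N$. Let $\N\subseteq\PP$ be a type ${\rm I}_n$ subfactor with matrix units $\{e_{ij}\}$. By Theorem \ref{single} for $\N'\cap\PP$, there is $z\in\N'\cap\PP$ such that $h,x\in\alg^*(\N,z)$.

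Every derivation from a matrix algebra into a bimodule is inner. So there is $\xi\in\U(\M)$ such that the derivation
\begin{equation*}
\delta'(a)=\delta(a)-(a\otimes I-I\otimes a^{\op})\xi
\end{equation*}
vanishes on $\N$. Since $z$ and $z^*$ commute with $\N$, the elements $\eta=\delta'(z)$ and $\eta=\delta'(z^*)$ satisfy $a\cdot\eta=\eta\cdot a$ for all $a\in\N$. Therefore $\eta=f\eta$, where
\begin{equation*}
f=\frac1n\sum_{i,j=1}^ne_{ij}\otimes e_{ji}^{\op}
\end{equation*}
is a projection of trace $1/n^2$. Thus both elements have rank at most $1/n^2$, and there is a projection $e\in\M\vt\M^{\op}$ of trace at least $1-2/n^2$ with $\delta'(z)e=\delta'(z^*)e=0$.

The map $a\mapsto\delta'(a)e$ is a derivation that vanishes on $\N$, at $z$ and at $z^*$. So it vanishes at $h$ and at $x$. From $\delta'(h)e=0$ and $\delta(h)=0$, we get $(h\otimes I-I\otimes h^{\op})\xi e=0$, and hence $\xi e=0$. Consequently $\delta(x)e=\delta'(x)e=0$, so that $\rk(\delta(x))\le2/n^2$. As $n$ is arbitrary, $\delta(x)=0$.
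\end{proof}

\begin{theorem}\label{main}
If $\M$ is a type ${\rm II}_1$ factor with property $\Gamma$, then every derivation $\M\to\U(\M)$ is inner. Hence $\beta_1^{(2)}(\M)=0$.
\end{theorem}

\begin{proof}
Subtract an inner derivation so that the given one vanishes at a diffuse element, and apply Proposition \ref{vanish} with $\PP=\M$. By \cite[Corollaries 3.4 and 3.7]{Thom}, $\beta_1^{(2)}(\M)$ is the dimension of the module of derivations modulo inner derivations, so it is zero.
\end{proof}

\begin{corollary}
Let a countably infinite group $G$ act freely and ergodically on a standard probability space $(X,\mu)$, preserving $\mu$. If the action is not strongly ergodic, then $\beta_1^{(2)}(L^\infty(X,\mu)\rtimes G)=0$.
\end{corollary}

\begin{proof}
A nontrivial almost invariant sequence of sets gives a nontrivial central sequence of projections. So the crossed product has property $\Gamma$.
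\end{proof}

\begin{remark}\label{failure}
The proof of Theorem \ref{main} uses property $\Gamma$ only through the conclusion of Theorem \ref{single} for corners of $\M$. Since the free group factors have outer derivations \cite{HKSY}, that conclusion fails for some corner of a free group factor.
\end{remark}

\section{Non-\texorpdfstring{$\Gamma$}{Gamma} factors with vanishing first \texorpdfstring{$L^2$}{L2}-Betti number}

In this section we construct a non-$\Gamma$ factor in which every element is, up to small rank, a polynomial in elements of subfactors with property $\Gamma$. All these subfactors will share a diffuse element. The method of adding commutation by iterated amalgamated free products, while keeping a property (T) subfactor irreducible, comes from Chifan, Ioana and Kunnawalkam Elayavalli \cite{CIKE}.

Let $\R$ be the hyperfinite ${\rm II}_1$ factor and $\Q=L(\mathrm{SL}_3(\ZZ))$. We use the following known facts.
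\begin{enumerate}[label={\rm(F\arabic*)}]
\item The factor $\R$ has the Haagerup property. If a type ${\rm II}_1$ factor $\PP$ has it, then so do its corners and the factors $\PP*L(\ZZ)$ and $\PP\vt\R$ (see \cite{Boca,Jol}).
\item Nonzero corners of $\Q$ have property (T), and no type ${\rm II}_1$ factor with property (T) embeds in one with the Haagerup property (see \cite{CJ,Popa}).
\item Let $\LL_1*_{\PP}\LL_2$ be a tracial amalgamated free product with $\Q\subseteq\LL_1$. If no nonzero corner of $\Q$ embeds in a corner of $\PP$, then the relative commutant of $\Q$ in $\LL_1*_{\PP}\LL_2$ is contained in $\LL_1$ (see \cite[Theorem 1.1]{IPP}).
\end{enumerate}

\begin{theorem}\label{full}
Every type ${\rm II}_1$ factor $\N$ with separable predual embeds in a non-$\Gamma$ type ${\rm II}_1$ factor $\M$ with separable predual such that every derivation $\M\to\U(\M)$ is inner. In particular, $\beta_1^{(2)}(\M)=0$.
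\end{theorem}

\begin{proof}
Put $\M_0=\N*\Q$, so that $\Q'\cap\M_0=\CC I$ by (F3). Fix a hyperfinite ${\rm II}_1$ subfactor $\R_0\subseteq\M_0$, and let $\mathfrak F_0=\{\R_0\}$. We construct increasing factors $\M_n$ with separable predual and with $\Q'\cap\M_n=\CC I$. Along with them we construct increasing countable families $\mathfrak F_n$ of subfactors of $\M_n$, whose members contain $\R_0$ and have both property $\Gamma$ and the Haagerup property.

Suppose that $\M_n$ and $\mathfrak F_n$ are given. Choose a countable, $\|\cdot\|_2$-dense, unital $*$-subalgebra $\A_n$ of $\M_n$ over the field $\mathbb Q(i)$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item if $n\ge1$, then $\A_n$ contains $\A_{n-1}$ and the unitary $u_{n-1}$ of the previous stage;
\item each contraction in $\A_n$ is half the sum of four unitaries in $\A_n$;
\item $\chi_{[0,t]}(|a|)\in\A_n$ for all $a\in\A_n$ and all rational $t>0$.
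\end{enumerate}
Such an algebra is obtained by closing a countable dense set under countably many operations.

Form $\M_n*L(\ZZ)$, and let $u_n$ be the canonical generator of $L(\ZZ)$. For unitaries $v,w\in\A_n$, the element $vu_nw$ is a Haar unitary that is free from $\M_n$. So, for $\PP\in\mathfrak F_n$, the algebra
\begin{equation*}
\widetilde\PP=W^*(\PP,vu_nw)\cong\PP*L(\ZZ)
\end{equation*}
is a type ${\rm II}_1$ factor with the Haagerup property. Enumerate these countably many algebras $\widetilde\PP$. Starting from $\LL=\M_n*L(\ZZ)$, replace $\LL$ by $\LL*_{\widetilde\PP}(\widetilde\PP\vt\R)$ for each of them in turn. Let $\M_{n+1}$ be the tracial inductive limit, and let $\mathfrak F_{n+1}$ consist of $\mathfrak F_n$ and all the factors $\widetilde\PP\vt\R$.

By (F1)--(F3), the relative commutant of $\Q$ stays trivial at each step. It also stays trivial in inductive limits, as one sees by taking conditional expectations onto the terms. In particular, all these algebras are factors. This completes the recursion.

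Let $\M$ be the tracial inductive limit of the $\M_n$. Then $\Q'\cap\M=\CC I$. So the conjugation representation of $\mathrm{SL}_3(\ZZ)$ on $L^2(\M)\ominus\CC I$ has no nonzero invariant vectors. By property (T), it has no almost invariant unit vectors. Thus $\M$ is a non-$\Gamma$ factor.

Now let $\delta:\M\to\U(\M)$ be a derivation. After subtracting an inner derivation, we may assume that $\delta(h)=0$ for a diffuse element $h\in\R_0$. We show that $\delta=0$ with the help of two claims. In both, $n_1<n_2<\cdots$ is an arbitrary increasing sequence.

\begin{claim}\label{freeseries}
If $v_j,w_j\in\A_{n_j}$ are unitaries, then $\delta$ vanishes at $\sum_{j\ge1}2^{-j}v_ju_{n_j}w_j$ and at its adjoint.
\end{claim}

Indeed, put $\PP_0=\R_0$, and let $\PP_j=W^*(\PP_{j-1},v_ju_{n_j}w_j)\vt\R$ be the corresponding member of $\mathfrak F_{n_j+1}\subseteq\mathfrak F_{n_{j+1}}$. This is an increasing sequence of subfactors with property $\Gamma$, so it generates a subfactor with property $\Gamma$. That subfactor contains $h$ and the series, and Proposition \ref{vanish} applies.

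\begin{claim}\label{anyseries}
If $b_j\in\A_{n_j}$ are contractions, then $\delta$ vanishes at $b=\sum_{j\ge1}4^{-j}b_j$.
\end{claim}

By (b), we may assume that each $b_j$ is unitary. Put
\begin{equation*}
y_m=\sum_{j=1}^m2^{-j}b_ju_{n_j},\qquad z_m=\sum_{j=1}^m2^{-j}u_{n_j}^*,
\end{equation*}
with $y_0=z_0=0$, and let $y$ and $z$ be their norm limits. Then
\begin{equation*}
yz=b+\sum_{j\ge1}2^{-j}b_ju_{n_j}z_{j-1}+\sum_{j\ge1}2^{-j}y_{j-1}u_{n_j}^* .
\end{equation*}
By (a), $y_{j-1}$ and $z_{j-1}$ are contractions in $\A_{n_j}$. By (b), each of the last two sums is therefore a linear combination of four elements covered by Claim \ref{freeseries}. That claim also covers $y$ and $z$. Hence $\delta(b)=0$.

Finally, let $x\in\M$ and $\theta>0$. Choose $n_1<n_2<\cdots$ and $a_j\in\A_{n_j}$ such that $\|x-a_j\|_2\to0$ and $\|a_j-a_{j-1}\|_2^2\le 2^{-j}16^{-j}\theta$ for $j\ge2$. The projections $f_j=\chi_{[0,4^{-j}]}(|a_j-a_{j-1}|)$ lie in $\A_{n_j}$ by (c), and $\tau(I-f_j)\le2^{-j}\theta$. The element
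\begin{equation*}
x'=a_1+\sum_{j\ge2}(a_j-a_{j-1})f_j
\end{equation*}
is an integer multiple of a series as in Claim \ref{anyseries}, so $\delta(x')=0$.

The difference $\rho=x-x'$ satisfies $\rho\big(\bigwedge_{j\ge2}f_j\big)=0$, so $\rk(\rho)\le\theta$. If $e$ is the range projection of $\rho$, then
\begin{equation*}
\delta(x)=\delta(e\rho)=(e\otimes I)\delta(\rho)+(I\otimes\rho^{\op})\delta(e).
\end{equation*}
Thus $\rk(\delta(x))\le2\theta$. Since $\theta$ is arbitrary, $\delta(x)=0$.
\end{proof}

\end{document}
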